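\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\cA{{\cal A}}\def\cH{{\cal H}}\def\cK{{\cal K}}\def\cM{{\cal M}}
\def\cN{{\cal N}}\def\cO{{\cal O}}\def\cQ{{\cal Q}}\def\cR{{\cal R}}
\def\cU{{\cal U}}\def\gA{\mathfrak A}\def\gC{\mathfrak C}
\def\tM{\widetilde{\cal M}}\def\br{{\mathbb R}}\def\bz{{\mathbb Z}}
\def\a{\alpha}\def\b{\beta}\def\f{\varphi}\def\om{\omega}
\def\Om{\Omega}\def\D{\Delta}\def\eps{\varepsilon}
\def\Ad{\mathrm{Ad}\,}\def\spec{\mathrm{sp}\,}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}

\begin{document}
\title{\huge Available Work and\\ the Existence of Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The available work of a state is the supremum of the energy that cyclic
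processes can extract from one copy of it. We show that, if a flow on a
factor of type III$_1$ admits one normal state with finite available
work, then it either has positive energy or has a normal KMS state at a
uniquely determined temperature $T>0$. In the latter case the available
work of every normal state equals $T$ times its entropy relative to
equilibrium. No stationarity, clustering or asymptotic abelianness is
assumed. In particular a passive state of type III$_1$ is a KMS state or
a ground state. The proof rests on a description of the passive states
of von Neumann algebras of any type.

As a consequence we determine the $\b$-holomorphic states of Guido and
Longo on these factors. At positive temperature they are the
perturbations of equilibrium by a conserved $L^p$ density, and the best
constant in their energy bound is its $L^p$ norm. We then dispense with
the hypothesis on the type for arbitrary factor states of translation
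invariant spin systems, and for quantum fields outside a black hole that
have a scaling limit on the horizon. In the second case, finite
available work forces the existence of an equilibrium state at the
Hawking temperature.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction.}
The second law of thermodynamics says that no work can be extracted from
an equilibrium state by a cyclic process. This paper concerns the states
that violate this law by at most a finite amount. Our main result is
that, for the infinite systems met in Statistical Mechanics and in
Quantum Field Theory, such a state already determines a temperature $T$.
When $0<T<\infty$ it also determines an equilibrium state, and the size
of the violation is exactly the excess of free energy.

{\it The second law and the KMS condition.}
Let $\a$ be a one-parameter automorphism group of an operator algebra,
with generator $\delta$. A cyclic process with propagator $u$ supplies
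the energy $-i\f(u^*\delta(u))$ to the state $\f$. The \emph{available
work}, called ergotropy for finite systems \cite{ABN}, is
\[
W(\f)=\sup_u\, i\f(u^*\delta(u))\in[0,\infty],
\]
and $\f$ is \emph{passive} if $W(\f)=0$. Pusz and Woronowicz \cite{PW}
proved that a passive state is a KMS state or a ground state under either
of two further hypotheses: that all its tensor powers are passive, or
that it is invariant and weakly clustering for a group commuting with
$\a$. Some hypothesis is needed, because a matrix algebra has many other
passive states \cite{Le}. The infinitesimal form of passivity was studied
by De Canni\`ere \cite{DC1} and Batty \cite{Ba1}. De Canni\`ere
\cite{DC2} showed that under certain conditions three copies suffice,
and Batty \cite{Ba2} analysed quasi-free Fermi states. Kuckert \cite{Ku}
proposed to regard the violation of passivity as a distance from
equilibrium.

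We shall see that one copy suffices as soon as the state generates a
factor of type III$_1$, and that $W(\f)=0$ can be relaxed to
$W(\f)<\infty$. For such a state, stationary or not, either the dynamics
is generated by a positive Hamiltonian $H$ affiliated with the factor and
$W(\f)=\f(H)$, or there are a unique $T>0$ and a unique normal KMS state
$\om_0$ at temperature $T$, and
\begin{equation}\label{intro1}
W(\f)=T\,S(\f\|\om_0),
\end{equation}
where $S$ is Araki's relative entropy (Proposition \ref{cov} and Theorem
\ref{main}). When $\om_0$ is given in advance, the inequality $\leq$ in
(\ref{intro1}) is the familiar entropy balance, and the meaning of
$TS$ as the work obtainable with the help of suitable auxiliary baths is
well known \cite{Do,BHORS}. Here $T$ and $\om_0$ belong to the
conclusion, and equality holds with no auxiliary system and no ergodic
hypothesis. Formula (\ref{intro1}) contains a strengthening of the
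transitivity theorem of Connes and St\o rmer \cite{CS}, which is not used
in the proof.

{\it Energy bounds and holomorphic states.}
Our starting point is the work of Guido and Longo \cite{GL}. They call a
stationary state $\om$ \emph{$\b$-holomorphic} if all its two-point
functions extend to a strip of width $\b$. They show that this amounts to
the energy bound
\begin{equation}\label{Cb}
C_\b(\om)\equiv\sup_{\|x\|\leq1}\|e^{-\b K/2}x\Om\|^2<\infty ,
\end{equation}
where $\Om$ and $K$ are the vector and the Hamiltonian of the GNS
representation, and they derive the KMS condition when $C_\b=1$ for all
tensor powers of $\om$ (see also \cite{Ku}). With Ruelle's
non-equilibrium steady states \cite{Ru} in mind, they end by asking for
the size of this class of states and for its distance from equilibrium.

The bound (\ref{Cb}) implies $W(\om)<\infty$, and this leads to an exact
answer in type III$_1$ (Theorem \ref{holo}). Apart from the positive
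energy case, $\om=\om_0(d\,\cdot)$, where $\om_0$ is a KMS state at an
inverse temperature $\b_0\geq\b$ and $d$ is a constant of the motion, and
\[
C_\b(\om)=\|d\|_{L^p(\om_0)},\qquad p=\frac{\b_0}{\b_0-\b}\ .
\]

{\it Lattice systems and black holes.}
The hypothesis on the type cannot simply be dropped: we give a passive
and holomorphic state of type III$_0$ that has no temperature. It can
however be replaced by the presence of degrees of freedom at infinity
that evolve non-trivially (Theorem \ref{res}). For a translation
invariant spin system these are provided by distant regions. Thus, for
non-periodic dynamics, every factor state with finite available work is
the trace, or has positive energy, or obeys (\ref{intro1}). The state
need not have any symmetry.

For a black hole they are provided by small regions near the bifurcation
surface. The thermal character of regular stationary states was proved
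for free fields by Kay and Wald \cite{KW}. For general fields, Haag,
Narnhofer and Stein \cite{HNS} used a scaling limit to fix the
temperature of a state already known to be KMS. Guido and Longo obtained
the KMS condition on the horizon algebra from (\ref{Cb}), with $\b$ at
least the inverse Hawking temperature, and from a translation symmetry of
the horizon. Assuming a scaling limit for one observable, we show that
finite available work, and hence (\ref{Cb}) for any $\b>0$, gives a KMS
state at the Hawking temperature on the whole exterior algebra (Theorem
\ref{hawking}).

{\it The method.}
The function $W$ is convex, and a state at which it has a tangent
functional is passive for a bounded perturbation of the dynamics.
Tangents abound by theorems of Bishop--Phelps type, which Israel
\cite{Is} applied to the pressure of lattice systems. To analyse a
passive state we use the projection associated with it in the continuous
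core, as in Haagerup and St\o rmer \cite{HS}. Passivity means that this
projection is a Fermi sea, so the Borchers--Arveson theorem produces a
Hamiltonian in the core. The temperature is the rate at which the dual
action shifts this Hamiltonian. Finally, a convex function is determined
by its tangents, and this gives (\ref{intro1}).

Section 1 contains the operator algebraic results. Section 2 applies them
to spin systems and to black holes.

\section{Available work and passive states}
\subsection{General properties}
A \emph{flow} on a unital C$^*$-algebra is a one-parameter automorphism
group $\a$ with norm continuous orbits. For a flow on a von Neumann
algebra the orbits are required to be $\sigma$-weakly continuous, and
states are understood to be normal. In both cases $\delta$ is the
generator of $\a$ in the corresponding topology, and $\cU$ is the group
generated by the $e^{ix}$ with $x=x^*\in D(\delta)$. We set
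\[
w_\f(u)=-i\f(u^*\delta(u)),\qquad W(\f)=-\inf_{u\in\cU}w_\f(u),\qquad
\f_u=\f(u^*\cdot u).
\]
The Leibniz rule gives
\begin{equation}\label{duh}
w_\f(e^{ix})=\int_0^1\f(e^{-irx}\delta(x)e^{irx})\,\text{d}r,\qquad
w_\f(u'u)=w_\f(u)+w_{\f_u}(u').
\end{equation}
By the first identity $w_\f(e^{i\eps x})=\eps\f(\delta(x))+O(\eps^2)$, so
passive states are invariant. By the second,
\begin{equation}\label{coc}
W(\f_u)=W(\f)+w_\f(u),\quad\text{hence}\quad
\inf_{u\in\cU}W(\f_u)=0\ \text{ if }W(\f)<\infty .
\end{equation}

Let $X$ be a real Banach space and $f:X\to(-\infty,+\infty]$. We call
$(x,v)\in X\times X^*$ a \emph{tangent pair} for $f$ if $f+v$ attains its
minimum at $x$, that is, if $-v$ is a subgradient of $f$ at $x$.

\begin{Thm}\label{convex}{\rm \cite{BrRo}, \cite[Theorems A and B]{Ro}.}
Let $f,g:X\to(-\infty,+\infty]$ be convex, lower semicontinuous and not
identically $+\infty$.
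\begin{itemize}
\item[$(a)$] The points $x$ occurring in tangent pairs for $f$ are dense
in $\{f<\infty\}$.
\item[$(b)$] If every tangent pair for $f$ is a tangent pair for $g$,
then $f=g+c$ for some real constant $c$.
\end{itemize}
\end{Thm}

Let $\a$ be a flow on a von Neumann algebra $\cM$. We take for $X$ the
hermitian part of $\cM_*$, and we extend functions of states by $+\infty$
to the rest of $X$. On states $W$ is a supremum of continuous linear
functionals, so it is convex and lower semicontinuous. For $v=v^*\in\cM$,
let $\a^v$ be the flow with generator $\delta^v=\delta+i[v,\cdot\,]$.

\begin{Lemma}\label{tangent}
If $W\not\equiv\infty$ and $(\psi,v)$ is a tangent pair for $W$, then
$\psi$ is passive for $\a^v$.
\end{Lemma}
\begin{proof}
We have $W(\psi_u)+\psi_u(v)\geq W(\psi)+\psi(v)$ and $W(\psi)<\infty$.
By (\ref{coc}),
\begin{equation}\label{pert}
w_\psi(u)+\psi(u^*vu)-\psi(v)\geq0,\qquad u\in\cU .
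\end{equation}
The left hand side is $-i\psi(u^*\delta^v(u))$.
\end{proof}

The next proposition reduces the study of factor states of C$^*$-algebras
to that of von Neumann algebras.

\begin{Prop}\label{cov}
Let $\a$ be a flow on a C$^*$-algebra $\gA$ and $\f$ a factor state with
$W(\f)<\infty$. Then $\a$ induces a flow on $\cM=\pi_\f(\gA)''$. The
available work of a normal state is the same for $\gA$ and for $\cM$.
\end{Prop}
\begin{proof}
Apply Theorem \ref{convex}$(a)$ to the available work of the normal
states of $\cM$, computed in $\gA$. We get a normal state $\psi$ and
$v=v^*\in\cM$ such that (\ref{pert}) holds for the group $\cU$ of $\gA$.
With $u=e^{i\eps x}$, the first order in $\eps$ gives
$\psi(\delta(x))=-i\psi([v,x])$. Hence
$\|\psi\circ\a_t-\psi\|\leq2|t|\,\|v\|$.

Disjoint states are at distance $2$. So the factor states $\psi$ and
$\psi\circ\a_t$ are quasi-equivalent for small $t$, and therefore for all
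$t$. Thus each $\a_t$ induces an automorphism of $\cM$. The functionals
$\psi(a\cdot b)$, $a,b\in\gA$, have norm continuous orbits and span a
dense subspace of $\cM_*$, so these automorphisms form a flow. The last
assertion follows from (\ref{duh}) and Lemma \ref{dense} below.
\end{proof}

Let $\om$ be an invariant state of $\cM$, with support $s=s(\om)$ and GNS
vector $\Om\in\cH$. Define $K$ by $e^{itK}x\Om=\a_t(x)\Om$. Let $\D$ be
the modular operator of $(s\cM s,\Om)$ on $s\cH$, extended by $0$ on
$(1-s)\cH$. The operators $K$ and $\D$ commute, and we denote their joint
spectrum by $\Sigma_\om\subset\br\times[0,\infty)$. It contains $(0,1)$,
and the modular conjugation shows that
\begin{equation}\label{sym}
(k,D)\in\Sigma_\om,\ D>0\ \Longrightarrow\ (-k,D^{-1})\in\Sigma_\om .
\end{equation}
The state is KMS at inverse temperature $\b$ if $\D=e^{-\b K}$, and is a
ground state if $K\geq0$. For an invariant state of a C$^*$-algebra these
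notations refer to $\pi_\om(\gA)''$.

\subsubsection{Appendix. The generator and the joint spectrum}
\begin{Lemma}\label{dense}
Let $\pi:\gA\to\cM$ be a representation with weakly dense range that
intertwines two flows. Let $x\in\cM$ be in the domain of the generator.
There is a net $x_i$ in the domain of the generator on $\gA$, selfadjoint
if $x$ is, such that $x_i$ and $\delta(x_i)$ are bounded and their images
converge $^*$-strongly to $x$ and $\delta(x)$.
\end{Lemma}
\begin{proof}
The map $R=(1-\delta)^{-1}=\int_0^\infty e^{-t}\a_t\,\text{d}t$ is normal
and completely positive on $\cM$, hence $^*$-strongly continuous on
bounded sets. By Kaplansky's theorem, approximate $x-\delta(x)$ by a
bounded net $y_i$ from $\gA$. Put $x_i=R(y_i)$, so that
$\delta(x_i)=x_i-y_i$.
\end{proof}

For $\om$ invariant and $y\in D(\delta)$ we put
\[
q_\om(y)=\big(\om(y^*y),\,-i\om(y^*\delta(y)),\,\om(yy^*),\,
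-i\om(y\delta(y^*))\big)\in\br^4 .
\]
\begin{Lemma}\label{quad}
If $(k,D)\in\Sigma_\om$, then $(1,k,D,-kD)$ is in the closure of the
range of $q_\om$.
\end{Lemma}
\begin{proof}
By Lemma \ref{dense} it is enough to treat von Neumann algebras. For
$y,y'\in\cM s$ we have
$\om(y'y^*)=\langle\D^{1/2}y\Om,\D^{1/2}y'\Om\rangle$, scalar products
being linear in the second variable. So for $y\in\cM s\cap D(\delta)$ and
$\xi=y\Om$,
\begin{equation}\label{qxi}
q_\om(y)=\big(\|\xi\|^2,\ \langle\xi,K\xi\rangle,\ \|\D^{1/2}\xi\|^2,\
-\langle\D^{1/2}\xi,K\D^{1/2}\xi\rangle\big).
\end{equation}
Take a unit vector $\eta$ in the spectral subspace of a small ball around
$(k,D)$, and $f\in C_c^\infty(\br)$ with $f(K)\eta=\eta$. Since
$\cM s\Om$ is a core for $\D^{1/2}$, there are $x_j\in\cM s$ with
$x_j\Om\to\eta$ in the graph norm. Averaging $\a_t(x_j)$ against the
Fourier transform of $f$ gives $y_j\in\cM s\cap D(\delta)$ with
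$y_j\Om=f(K)x_j\Om$. Then $q_\om(y_j)$ tends to the right hand side of
(\ref{qxi}) at $\xi=\eta$. Now shrink the ball.
\end{proof}

\begin{Lemma}\label{bdd}
Let $\om$ be a faithful invariant state of $\cM$ and $\b>0$. If
$\b K+\log\D$ is bounded, there is a selfadjoint $b$ in the centralizer
of $\om$ such that $\om(e^{-b}\,\cdot)$ is a KMS state at inverse
temperature $\b$.
\end{Lemma}
\begin{proof}
Let $\sigma$ be the modular group of $\om$. The group $\a_{\b t}\sigma_t$
is norm continuous, so it equals $\Ad e^{itb}$ with $b=b^*\in\cM$, by the
Kadison--Sakai theorem. It preserves $\om$, so $b$ is in the centralizer.
The modular group of $\om(e^{-b}\,\cdot)$ is
$\Ad e^{-itb}\circ\sigma_t=\a_{-\b t}$. Adding a constant to $b$
normalizes this functional.
\end{proof}

\subsection{Passive states and the continuous core}
From now on $\cM$ has separable predual. We first recall the facts we
need about its core, see \cite{Ta,Te,HS}. This is a von Neumann algebra
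$\tM$ with a faithful normal semifinite trace $\tau$ and a flow $\theta$
such that $\tau\circ\theta_r=e^{-r}\tau$ and $\tM^\theta=\cM$. A positive
normal functional $\om$ on $\cM$ corresponds to a positive operator
$h_\om$ affiliated with $\tM$, with support $s(\om)$, such that
$\theta_r(h_\om)=e^{-r}h_\om$ and
\begin{equation}\label{trace}
\tau(g(h_\om)x)=\om(x)\int_0^\infty g(\lambda)\lambda^{-2}\,
\text{d}\lambda,\qquad x\in\cM,
\end{equation}
for bounded Borel functions $g$ vanishing near $0$. If $\om$ is faithful,
then $h_\om^{it}$ implements the modular group $\sigma^\om$, and
generates $\tM$ together with $\cM$.

Each automorphism $\a$ of $\cM$ has a canonical extension $\tilde\a$,
which preserves $\tau$, commutes with $\theta$ and maps $h_\om$ to
$h_{\om\circ\a^{-1}}$. Flows extend to flows. The extensions of $\Ad u$
and $\sigma^\om_t$ are $\Ad u$ and $\Ad h_\om^{it}$. If $\cM$ is a factor
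of type III$_1$, then $\tM$ is a factor. If $\cM$ is of type
III$_\lambda$, $0<\lambda<1$, then $\theta_{|\log\lambda|}$ is trivial on
the centre of $\tM$.

\begin{Thm}\label{BA}{\rm \cite{Bo,Ar}, \cite[Theorem 3.2.46]{BR}.}
Let $\cN$ be a von Neumann algebra on $\cK$, and $A\geq0$ a selfadjoint
operator such that $e^{itA}$ normalizes $\cN$. Then
$e^{itA}=e^{itA_1}e^{itA_2}$, with $A_1\geq0$ affiliated with $\cN$ and
$A_2\geq0$ affiliated with $\cN'$.
\end{Thm}
\noindent The positivity of $A_2$ comes from Arveson's choice of $A_1$.
Its spectral subspace for $[r,\infty)$ is
$\bigcap_{r'<r}[\cN[r',\infty)\cK]$, where $\cN[r',\infty)$ is the
spectral subspace of $\Ad e^{itA}$, and this lies in the spectral
subspace of $A$ for $[r,\infty)$.

\begin{Thm}\label{passive}
Let $\a$ be a flow on a von Neumann algebra $\cM$ and $\om$ an invariant
state. Let $e=1_{(1,\infty)}(h_\om)$, and let $z$ be the product of the
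central supports of $e$ and of $1-e$ in $\tM$. The following are
equivalent:
\begin{itemize}
\item[$(i)$] $\om$ is passive;
\item[$(ii)$] $-i\om(x\delta(x))\geq0$ for all $x=x^*\in D(\delta)$;
\item[$(iii)$] $k(1-D)\geq0$ for all $(k,D)\in\Sigma_\om$;
\item[$(iv)$] on $\tM z$ one has $\tilde\a_t=\Ad e^{itH}$, where $H$ is
selfadjoint, affiliated with $\tM z$, and $He\leq0\leq H(1-e)$.
\end{itemize}
\end{Thm}
\begin{proof}
Write $h=h_\om$ and $s=s(\om)$. Note that $\tilde\a$ fixes $h$, $e$ and
$z$. In particular an operator $H$ implementing $\tilde\a$ on $\tM z$
commutes with them.

$(i)\Rightarrow(ii)$: Since $\om\circ\delta=0$, we have
$\om(\delta(x)x)=-\om(x\delta(x))$. Then (\ref{duh}) gives
$w_\om(e^{i\eps x})=-i\eps^2\om(x\delta(x))+O(\eps^3)$.

$(ii)\Rightarrow(iii)$: Applying $(ii)$ to the real and imaginary parts
of $y$ gives
\begin{equation}\label{two}
-i\om(y^*\delta(y))-i\om(y\delta(y^*))\geq0,\qquad y\in D(\delta).
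\end{equation}
Now use Lemma \ref{quad}.

$(iii)\Rightarrow(iv)$: By (\ref{trace}), the map
$x\Om\otimes g\mapsto xg(h)$ extends to an isometry
\begin{equation}\label{V}
\cH\otimes L^2(\br_+,\lambda^{-2}\text{d}\lambda)\longrightarrow
L^2(\tM,\tau)s .
\end{equation}
To see that it is onto, add to $\om$ a positive functional with support
$1-s$, and call the sum $\om'$. Since
$h_{\om'}^{it}xg(h)=\sigma_t^{\om'}(x)h^{it}g(h)$, the range is invariant
under left multiplication by $\tM$. It contains every $g(h)$, so it is
all of $L^2(\tM,\tau)s$.

Under (\ref{V}), $\tilde\a_t$ becomes $e^{itK}\otimes1$, and right
multiplication by $h$ becomes $1\otimes\lambda$. Left multiplication by
$h$ becomes $\D\otimes\lambda$, because
$h^{it}xg(h)=\sigma_t^{\om'}(sxs)h^{it}g(h)$. Hence
\[
\cK=(1-e)L^2(\tM,\tau)e
\]
corresponds to the spectral subspace $\{\D\lambda\leq1<\lambda\}$. This
is contained in $\{\D<1\}$. By $(iii)$, the generator of $\tilde\a$ on
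$\cK$ is positive.

The algebra $(1-e)\tM(1-e)z$ acts faithfully on $\cK$ from the left, and
its commutant is the faithful right action of $e\tM ez$. Theorem \ref{BA}
gives $H_+\geq0$ affiliated with the first algebra and $H_-\leq0$
affiliated with the second, such that
\[
\tilde\a_t(y)=e^{itH_+}\,y\,e^{-itH_-},\qquad y\in\cK .
\]
Put $H=H_+\oplus H_-$. As $\tau(e)=1$, the space $\cK$ contains
$(1-e)\tM e$, which generates $\tM z$. So $\tilde\a_t=\Ad e^{itH}$ on
$\tM z$.

$(iv)\Rightarrow(i)$: By (\ref{trace}), $\om=\om_1+\om_2$ with
$\om_1=\tau(ez\,\cdot)$ and $\om_2=\tau(e(1-z)\,\cdot)$. The projection
$e(1-z)$ is central, so $\om_2$ is an invariant finite trace on $\cM$.
By (\ref{duh}), $w_{\om_2}=0$.

Let $u\in\cU$. The vector $uez\in L^2(\tM z,\tau)$ is in the domain of
the generator of $\tilde\a$. Let $\mu$ be its joint spectral measure for
left and right multiplication by $H$. Then $k_1-k_2$ is $\mu$-integrable,
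and by Fubini's theorem
\[
w_{\om_1}(u)=\int(k_1-k_2)\,\text{d}\mu(k_1,k_2)
=\int_\br\big(\mu\{k_2\leq r\}-\mu\{k_1\leq r\}\big)\,\text{d}r .
\]
With $P_r=1_{(-\infty,r]}(H)\in\tM z$ we have
\[
\mu\{k_2\leq r\}=\tau(eP_r),\qquad
\mu\{k_1\leq r\}=\|P_ruez\|_2^2\leq\min\{\tau(P_r),\tau(ez)\}.
\]
Now $P_r\leq ez$ for $r<0$ and $P_r\geq ez$ for $r\geq0$. So the last
minimum equals $\tau(eP_r)$, and $w_{\om_1}(u)\geq0$.
\end{proof}

\begin{Thm}\label{onecopy}
Let $\om$ be a passive state for a flow on a factor $\cM$ of type
{\rm III}$_\lambda$, $0<\lambda\leq1$. Then either $\om$ is a ground
state, or $\om$ is faithful and
\[
\|\b K+\log\D\|\leq2|\log\lambda|
\]
for some $\b\in(0,\infty)$. In particular, a passive state of a factor of
type {\rm III}$_1$ is a ground state or a KMS state.
\end{Thm}
\begin{proof}
Let $\ell=|\log\lambda|$ if $\lambda<1$, and let $\ell>0$ be arbitrary if
$\lambda=1$. Then $\theta_\ell$ is trivial on the centre of $\tM$. The
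projections $e_r=\theta_r(e)=1_{(e^r,\infty)}(h_\om)$ have trace $e^{-r}$
and decrease strictly. Their central supports are thus both monotone and
periodic in $r$, hence constant. So they lie in the centre of $\cM$ and
equal $1$. The same applies to $1-e_r$, and therefore $z=1$.

Take $H$ as in Theorem \ref{passive}. Since $\theta_r(H)$ also implements
$\tilde\a$, we have $\theta_r(H)=H+c_r$ with $c_r$ affiliated with the
centre. From
\[
c_r+\theta_r(c_\ell)=c_{r+\ell}=c_\ell+\theta_\ell(c_r)=c_\ell+c_r
\]
we see that $c_\ell$ is $\theta$-invariant. So $c_\ell=T\ell$ for a real
number $T$. Applying $\theta_{n\ell}$ to the inequalities for $H$ gives
\begin{equation}\label{levels}
(H+Tn\ell)e_{n\ell}\leq0\leq(H+Tn\ell)(1-e_{n\ell}),\qquad n\in\bz .
\end{equation}
On the non-zero projection $e_{n\ell}-e_{(n+1)\ell}$ we thus have
$-T(n+1)\ell\leq H\leq-Tn\ell$. Hence $T\geq0$, and
$|H+T\log h_\om|\leq T\ell$ on $s(\om)$.

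If $T=0$, then $H\geq0$ and $Hs(\om)=0$. The generator of $\tilde\a$ on
$L^2(\tM,\tau)s(\om)$ is then positive, so $K\geq0$ by (\ref{V}).

If $T>0$, then (\ref{levels}) gives $H\geq-Tn\ell$ on $1-s(\om)$ for
every $n\in\bz$, which forces $s(\om)=1$. By (\ref{V}),
$(K+T\log\D)\otimes1$ is the commutator with $H+T\log h_\om$, so its norm
is at most $2T\ell$. Put $\b=1/T$. If $\lambda=1$, we may replace $\ell$
by $\ell/n$ without changing $T$, and let $n\to\infty$.
\end{proof}

\subsection{Available work and relative entropy}
We say that a flow on a factor $\cM$ has \emph{positive energy} if
$\a_t=\Ad e^{itH}$, with $H$ affiliated with $\cM$ and bounded below. We
then normalize $H$ by $\inf\spec H=0$. This property passes from $\a$ to
$\a^v$ and back. It holds whenever there is a ground state $\psi$, and
then $\psi(H)=0$ \cite[Proposition 5.3.19]{BR}.

We shall use Araki's perturbation theory in the following form, see
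\cite[Section 5.4.1]{BR} and \cite[Chapter 12]{OP}. Suppose that a flow
$\a$ on a factor has a KMS state $\om_0$ at inverse temperature $\b>0$,
and let $v=v^*\in\cM$. Then $\a^v$ has exactly one KMS state at inverse
temperature $\b$, and this state minimizes
$\f\mapsto S(\f\|\om_0)+\b\f(v)$. The relative entropy
$S(\cdot\,\|\om_0)$ is convex and lower semicontinuous.

\begin{Thm}\label{main}
Let $\a$ be a flow on a factor $\cM$ of type {\rm III}$_1$. Exactly one
of the following holds.
\begin{itemize}
\item[$(a)$] $\a$ has a KMS state $\om_0$ at some inverse temperature
$\b_0\in(0,\infty)$. The pair $(\b_0,\om_0)$ is unique, and
$W(\f)=\b_0^{-1}S(\f\|\om_0)$ for every state $\f$.
\item[$(b)$] $\a$ has positive energy, and $W(\f)=\f(H)$ for every state
$\f$.
\item[$(c)$] $W(\f)=\infty$ for every state $\f$.
\end{itemize}
Case $(c)$ occurs only if $\a$ has neither a KMS state at positive
temperature nor positive energy.
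\end{Thm}
\begin{proof}
Say that $\a$ has temperature $T>0$ if it has a KMS state $\om_0$ at
inverse temperature $1/T$, and that it has temperature $0$ if it has
positive energy. In either case
\[
\tilde\a_t=\Ad U_t,\qquad\theta_r(U_t)=e^{iTrt}U_t,
\]
with $U_t=h_{\om_0}^{-iTt}$ or $U_t=e^{itH}$. Since $\tM$ is a factor,
$U_t$ is unique up to a phase. So a flow has at most one temperature.
Moreover $\a^v$ has temperature $T$ if and only if $\a$ does.

If $\a$ has a temperature, then $W\not\equiv\infty$. Indeed a KMS state
is passive, and in the positive energy case $w_\f(u)\geq-\f(H)$ when $\f$
is given by a vector in $D(H)$. Conversely, let $W\not\equiv\infty$. By
Theorem \ref{convex}$(a)$ there is a tangent pair $(\psi,v)$ for $W$. By
Lemma \ref{tangent} and Theorem \ref{onecopy}, $\psi$ is a KMS state or a
ground state for $\a^v$. So $\a$ has a temperature $T$.

It remains to show that $W$ then equals the convex, lower semicontinuous
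function
\[
F(\f)=T\,S(\f\|\om_0)\ \text{ if }T>0,\qquad
F(\f)=\f(H)\ \text{ if }T=0 .
\]
Let $(\psi,v)$ be any tangent pair for $W$. Again $\psi$ is a KMS state
or a ground state for $\a^v$, and the temperature must be $T$. If $T>0$,
then $\psi$ minimizes $F(\f)+\f(v)$ by perturbation theory. If $T=0$,
then $\psi(H+v)=\inf\spec(H+v)$, and the same conclusion holds. Thus
$(\psi,v)$ is a tangent pair for $F$. By Theorem \ref{convex}$(b)$,
$W=F+c$. Finally $\inf F=0$, and $\inf W=0$ by (\ref{coc}), so $c=0$.
\end{proof}

\begin{Cor}\label{transitive}
Let $\om$ be a faithful state of a factor of type {\rm III}$_1$. If
$S(\f\|\om)<\infty$, there are unitaries $u_n$ with
$S(\f_{u_n}\|\om)\to0$.
\end{Cor}
\begin{proof}
Apply Theorem \ref{main} and (\ref{coc}) to $\a_t=\sigma^\om_{-t}$.
\end{proof}

\begin{rem}\label{CSrem}
The states dominated by a multiple of $\om$ are norm dense, and
$\|\f-\om\|^2\leq2S(\f\|\om)$. So the corollary implies that $\om$ is in
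the closure of the unitary orbit of every state, which is the
Connes--St\o rmer theorem. No factor other than $\mathbb C$ and those of
type III$_1$ has this property \cite{CS}. Hence, among factors other than
$\mathbb C$, the validity of the formula in $(a)$ characterizes type
III$_1$.

For type III$_\lambda$, $0<\lambda<1$, the existence of a temperature
survives. If $W\not\equiv\infty$, then $\a$ has positive energy or a KMS
state, by Theorem \ref{convex}$(a)$, Lemma \ref{tangent}, Theorem
\ref{onecopy} and Lemma \ref{bdd}.
\end{rem}

\subsection{The holomorphic states}
Let $\om$ be an invariant state and $\b>0$. Define $C_\b(\om)$ by
(\ref{Cb}), with the value $\infty$ if some $x\Om$ is outside the domain
of $e^{-\b K/2}$. By \cite[Section 1.1]{GL}, $\om$ is $\b$-holomorphic if
and only if $C_\b(\om)<\infty$, and $C_\b(\om)$ is the same for a
C$^*$-algebra and for its weak closure. Since
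$w_\om(u)=\langle u\Om,Ku\Om\rangle$, Jensen's inequality gives
\begin{equation}\label{jensen}
W(\om)\leq\b^{-1}\log C_\b(\om).
\end{equation}
If $\a$ has a faithful KMS state $\om_0$, the invariant states are the
states $\om_0(d\,\cdot)$ with $d\geq0$ affiliated with the fixed point
algebra $\cM^\a$ \cite{PT}. We write $\|d\|_p=\om_0(d^p)^{1/p}$, and
$\|d\|_\infty$ for the operator norm.

\begin{Thm}\label{holo}
Let $\a$ be a flow on a factor of type {\rm III}$_1$, $\om$ an invariant
state and $\b>0$. In the three cases of Theorem \ref{main} we have,
respectively:
\begin{itemize}
\item[$(a)$] if $\om=\om_0(d\,\cdot)$, then $C_\b(\om)=\|d\|_p$ with
$p=\b_0/(\b_0-\b)$ for $\b\leq\b_0$, and $C_\b(\om)=\infty$ for
$\b>\b_0$;
\item[$(b)$] $C_\b(\om)=\om(e^{\b H})$;
\item[$(c)$] $C_\b(\om)=\infty$.
\end{itemize}
\end{Thm}
\begin{proof}
Case $(c)$ follows from (\ref{jensen}). For the others we work in the
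Haagerup spaces $L^q(\cM)$ \cite{Te}, with $\Om=h_\om^{1/2}$.

$(a)$: Let $h_0=h_{\om_0}$, let $\D_0$ be the modular operator of
$\om_0$, and put $\gamma=\b/\b_0$. Then $e^{-\b K/2}$ is a restriction of
$\D_0^{\gamma/2}$. Right multiplication by $1_{[0,n]}(d)$ commutes with
$\D_0$ and increases to $1$. So, with $d_n=d\,1_{[0,n]}(d)$,
\[
C_\b(\om)=\sup_nC_n,\qquad
C_n=\sup_{\|x\|\leq1}\|\D_0^{\gamma/2}(xd_n^{1/2}h_0^{1/2})\|_2^2 .
\]

Let $\gamma<1$. Put $b_n=(d_n^ph_0)^{1/2p}$, so that
$\|b_n\|_{2p}^2=\|d_n\|_p$. The vector in the definition of $C_n$ is
$h_0^{\gamma/2}xb_n$. Since $\frac\gamma2+\frac1{2p}=\frac12$, H\"older's
inequality gives $C_n\leq\|d_n\|_p$. By Remark \ref{CSrem} there are
unitaries $u_j$ such that $u_jd_n^ph_0u_j^*\to\|d_n\|_p^p\,h_0$ in $L^1$.
The map $h\mapsto h^{1/2p}$ is continuous from $L^1_+$ to $L^{2p}_+$
\cite{Ko}. Hence
\[
\|h_0^{\gamma/2}u_jb_n\|_2^2=\|h_0^{\gamma/2}u_jb_nu_j^*\|_2^2
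\longrightarrow\|d_n\|_p ,
\]
and $C_n=\|d_n\|_p$.

Let $\gamma=1$. Then
$C_n=\sup_{\|x\|\leq1}\om_0(xd_nx^*)\leq\|d_n\|_\infty$. As $\cM$ is of
type III, we can take $xx^*=1$ with $x^*x$ any non-zero spectral
projection of $d_n$. This gives equality.

Let $\gamma>1$, and suppose that $C_\b(\om)<\infty$. Choose $n$ with
$P=1_{[1/n,n]}(d)\neq0$. For $y\in\cM P$ we have
$yh_0^{1/2}=yd^{-1/2}P\Om$, so $\|\D_0^{\gamma/2}(yh_0^{1/2})\|_2\leq
C\|y\|$ for a constant $C$. Take $y_j$ with $y_jy_j^*=1$, such that the
$y_j^*y_j$ are mutually orthogonal subprojections of $P$. H\"older's
inequality for the spectral measure of $\D_0$ gives the contradiction
\[
1=\|\D_0^{1/2}(y_jh_0^{1/2})\|_2\leq
C^{1/\gamma}\,\|y_jh_0^{1/2}\|_2^{1-1/\gamma}\longrightarrow0 .
\]

$(b)$: Here $K$ is the difference of left and right multiplication by
$H$, and $H$ commutes with $h_\om$. Thus
\[
\|e^{-\b K/2}x\Om\|=
\sup_n\|e^{-\b H/2}x\,e^{\b H/2}1_{[0,n]}(H)\Om\| .
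\]
The square of this is at most $\om(e^{\b H})$ if $\|x\|\leq1$. It is at
least $e^{-\b\eps}\om(e^{\b H})$ if $x$ is an isometry with range
projection $1_{[0,\eps]}(H)$.
\end{proof}

In particular, in case $(a)$ the equality $C_\b(\om)=1$ forces $d=1$.
So in type III$_1$ the characterization of equilibrium in \cite{GL} needs
no tensor powers.

\subsection{Case where a reservoir is present}
We now make no hypothesis on the type. Let $\a$ be a flow on a
C$^*$-algebra $\gA$, let $\f$ be a factor state, and put
$\cM=\pi_\f(\gA)''$. We omit the symbol $\pi_\f$. Let $\gC$ be the
C$^*$-algebra of bounded sequences $a=(a_n)$ in $\gA$ such that
\[
\lim_{n\to\infty}\|[a_n,y]\|=0\quad(y\in\gA),\qquad
\lim_{t\to0}\sup_n\|\a_t(a_n)-a_n\|=0 .
\]
The termwise action of $\a$ is a flow on $\gC$. Below, limits in $n$ are
taken along a fixed free ultrafilter. The weak limit of $a_n$ is central
in $\cM$, hence a scalar $\chi(a)$. This defines a state $\chi$ of $\gC$,
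which does not change if $\f$ is replaced by another normal state. Put
\[
F_a(t)=\chi(a^*\a_t(a)),\qquad G_a(t)=\chi(\a_t(a)a^*).
\]
We say that $\f$ \emph{has a reservoir} if some $F_a$ is non-constant.
The reservoir is \emph{aperiodic} if the functions $F_a$ have no common
non-zero period.

\begin{Thm}\label{res}
Let $\f$ be a factor state with a reservoir and with $W(\f)<\infty$. Then
$\a$ induces a flow on $\cM$, and one of the following holds:
\begin{itemize}
\item[$(a)$] there is a normal KMS state $\om_0$ at some inverse
temperature $\b_0\in(0,\infty)$;
\item[$(b)$] the flow has positive energy;
\item[$(c)$] $\f$ is a trace.
\end{itemize}
If $(a)$ holds and the reservoir is aperiodic, then $\cM$ is of type
{\rm III}$_1$, and so $W=\b_0^{-1}S(\cdot\,\|\om_0)$ on all normal
states.
\end{Thm}
\begin{proof}
The flow exists by Proposition \ref{cov}. Let $(\psi,v)$ be a tangent
pair for $W$. By Lemma \ref{tangent}, $\psi$ is passive for $\a^v$. The
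symbols $K$, $\D$, $\Sigma_\psi$ will refer to $\psi$ and $\a^v$. For $a$
in the domain of the generator on $\gC$ we have
$\psi(\delta(a_n))=-i\psi([v,a_n])\to0$, because $a_n$ tends weakly to a
scalar. So $\chi$ is invariant.

{\it Step 1.} We claim that, for $(k,D)\in\Sigma_\psi$,
$(E,\rho)\in\Sigma_\chi$ and every integer $m\geq0$,
\begin{equation}\label{star}
(k+mE)(1-D\rho^m)+c\,(1+D\rho^m)\geq0,\qquad c=2\|v\| .
\end{equation}
For $y\in D(\delta)\subset\gA$ put
$r(y)=\mathrm{Re}\,\psi(-iy^*\delta(y)-y^*yv)$, so that
\begin{equation}\label{r}
-i\psi(y^*\delta^v(y))=r(y)+\psi(y^*vy).
\end{equation}
Let $\cQ\subset\br^4$ be the closure of the set of points
$(\psi(y^*y),r(y),\psi(yy^*),r(y^*))$. By (\ref{two}) for $\a^v$,
\begin{equation}\label{Q}
r+r'+\|v\|(p+p')\geq0,\qquad(p,r,p',r')\in\cQ .
\end{equation}
Let $a\in\gC$ be in the domain of the generator, and write
$q_\chi(a)=(p_1,r_1,p_1',r_1')$. Replace $y$ by $y_n=ya_n$. Up to terms
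tending to $0$ in norm,
\[
y_n^*y_n=y^*y\,a_n^*a_n,\qquad
y_n^*\delta(y_n)=y^*\delta(y)\,a_n^*a_n+y^*y\,a_n^*\delta(a_n),
\]
and similarly for the adjoints. Taking weak limits, we see that $\cQ$ is
stable under
\[
(p,r,p',r')\mapsto(pp_1,\ rp_1+pr_1,\ p'p_1',\ r'p_1'+p'r_1').
\]
By Lemma \ref{quad}, this remains true for
$(p_1,r_1,p_1',r_1')=(1,E,\rho,-E\rho)$.

The flows $\a$ and $\a^v$ on $\cM$ have generators with the same domain.
So by Lemmas \ref{quad} and \ref{dense} and by (\ref{r}), $\cQ$ contains
a point $(1,r,D,r')$ with $r\leq k+\|v\|$ and $r'\leq(-k+\|v\|)D$.
Applying the above map $m$ times gives
\[
\big(1,\ r+mE,\ D\rho^m,\ \rho^m(r'-mED)\big)\in\cQ ,
\]
and (\ref{Q}) yields (\ref{star}).

{\it Step 2.} Since $\f$ has a reservoir, we can fix
$(E,\rho)\in\Sigma_\chi$ with $E\neq0$, independently of the tangent
pair.

Suppose $\rho=0$. Then (\ref{star}) with $m=1$ gives $K\geq-E-c$. The
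GNS representation of $\psi$ is faithful on the factor $\cM$, so $\a^v$
has positive energy by Theorem \ref{BA}. This gives $(b)$.

Suppose $\rho>0$. By (\ref{sym}) we may assume $E>0$, and (\ref{star})
holds for all $m\in\bz$. Taking $(k,D)=(0,1)$ and $m\to\infty$ shows that
$\rho\leq1$. Write $\rho=e^{-\b_0E}$, with $\b_0\geq0$. When
$k'=k+mE<0$, inequality (\ref{star}) reads
\begin{equation}\label{ratio}
De^{-\b_0mE}\geq\frac{|k'|-c}{|k'|+c}\ .
\end{equation}

If $\b_0=0$, letting $m\to-\infty$ gives $\D\geq1$. Then $\D=1$ by
(\ref{sym}), and $\psi$ is a trace. By Theorem \ref{convex}$(a)$, $\f$ is
a norm limit of such states $\psi$. This gives $(c)$.

If $\b_0>0$, choose $m$ so that $-3c-2E\leq k'\leq-3c-E$. Then
(\ref{ratio}) gives
\[
De^{\b_0k}\geq\tfrac12e^{-\b_0(3c+2E)},\qquad(k,D)\in\Sigma_\psi .
\]
So $\D$ has no kernel and $\psi$ is faithful. By (\ref{sym}),
$\b_0K+\log\D$ is bounded. By Lemma \ref{bdd}, $\a^v$ has a KMS state at
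inverse temperature $\b_0$, and hence so does $\a$. This gives $(a)$.

{\it Step 3.} Assume $(a)$, and let $\Om_0$ be the GNS vector of $\om_0$.
Let $E$ be in the spectrum of the GNS Hamiltonian $K_\chi$ of $\chi$. For
$\eps>0$ choose $a\in\gC$ with $\a$-spectrum in $[E-\eps,E+\eps]$ and
$\chi(a^*a)>0$. Let $P\in\cM^\a$ be a non-zero projection.

The operators $a_nP$ are uniformly bounded, and their spectra for the
modular group of $\om_0$ lie in a fixed compact set. So
$a_nP\Om_0=a_n'\Om_0$ for a bounded sequence $a_n'\in\cM'$. It follows
that $\|xa_nP\Om_0\|\leq C\|x\Om_0\|$ for $x\in\cM$, with $C$ independent
of $n$. By this estimate, the relation
\[
\lim_n\|xa_nP\Om_0\|^2=\chi(a^*a)\,\|xP\Om_0\|^2
\]
extends from $x\in\gA$ to $x\in\cM$. With $x=P$ we get $Pa_nP\neq0$ for
some $n$.

Thus the Connes spectrum $\Gamma(\a)$ contains $\spec K_\chi$. It is a
closed subgroup of $\br$, so it equals $\br$ if the reservoir is
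aperiodic. As $\a$ is a rescaled modular group, $\cM$ is then of type
III$_1$ \cite{Co}, and Theorem \ref{main} applies.
\end{proof}

We say that $\f$ has a reservoir \emph{at inverse temperature}
$\b\in(0,\infty)$ if some non-constant $F_a$ extends to a bounded
continuous function on $0\leq\Im t\leq\b$, holomorphic in the interior,
with $F_a(t+i\b)=G_a(t)$.

\begin{Cor}\label{zeroth}
If $\f$ has a reservoir at inverse temperature $\b$ and $W(\f)<\infty$,
then case $(a)$ holds with $\b_0=\b$. If $\f$ has reservoirs at two
different temperatures, then every normal state has infinite available
work, and none is $\b'$-holomorphic for any $\b'>0$.
\end{Cor}
\begin{proof}
Let $W(\f)<\infty$. As $\chi$ is invariant,
$F_a(t)=\int e^{itk}\text{d}\mu(k)$ and
$G_a(t)=\int e^{itk}\text{d}\nu(k)$ for finite positive measures
$\mu,\nu$. The hypothesis says that $\text{d}\nu=e^{-\b k}\text{d}\mu$
and that $\mu$ is not concentrated at $0$.

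In case $(c)$ we would have $\mu=\nu$, which is impossible. In case
$(b)$, let $b\in\gC$ have $\a$-spectrum in $(-\infty,-2\eps]$. Then every
$b_n$ annihilates the range of $1_{[0,\eps]}(H)$, so $\chi(b^*b)=0$. Thus
$\chi$ is a ground state, $\mu$ lives on $[0,\infty)$ and $\nu$ lives on
$(-\infty,0]$. This is again impossible. In case $(a)$, $\chi$ is a
weak$^*$ limit of the KMS states $a\mapsto\om_0(a_n)$. So
$\text{d}\nu=e^{-\b_0k}\text{d}\mu$, and $\b_0=\b$.

The second assertion follows, using (\ref{jensen}), because $\chi$ is the
same for all normal states.
\end{proof}

\subsubsection{Appendix. A passive state without a temperature}
Let $N_n=2^{10^n}$ and $l_n=\log N_n$ for $n\geq1$. Let $T_n=1$ for even
$n$ and $T_n=2$ for odd $n$. In the $n$-th factor of
$\gA=\bigotimes_nM_{1+N_n}(\mathbb C)$, let $P_n$ be a projection of rank
$N_n$. Let $\a$ be the product flow with Hamiltonians $T_nl_nP_n$, and
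let $\om$ be the product state with densities
$\frac12(1-P_n)+\frac1{2N_n}P_n$.

The operators $K$ and $-\log\D$ are jointly diagonal. Their eigenvalues
are the finite sums $k=\sum\epsilon_nT_nl_n$ and $l=\sum\epsilon_nl_n$,
with $\epsilon_n\in\{0,\pm1\}$. The last non-zero term dominates each
sum, so $k$ and $l$ have the same sign and $|k|\leq3|l|$. Hence $\om$ is
passive, by Theorem \ref{passive}. Also $e^{-K/3}\leq1+\D$, so
$C_{1/3}(\om)\leq2$.

Every normal state $\f$ satisfies $\f(P_n)\to\frac12$. A KMS state at
inverse temperature $\b$ satisfies
$\f(P_n)/\f(1-P_n)=N_n^{1-\b T_n}$, so it is never normal. If the flow
had positive energy, the matrix units lowering the energy by $T_nl_n$
would give $P_n\leq1_{[T_nl_n,\infty)}(H)\to0$, which is also excluded.

Finally, $\sum_n(1-|\cos(tl_n/2)|)$ diverges for $t=2\pi/(3\log2)$. So
the modular group is not inner, and the factor is of type III \cite{Co}.
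By Remark \ref{CSrem} and Theorem \ref{main}, it is of type III$_0$.

\section{Lattice systems and the Hawking temperature}
We now exhibit the reservoir in two physical situations.

\subsection{Quantum spin systems}
Let $\gA$ be the quasi-local algebra of a quantum spin system on
$\bz^\nu$. Let $\a$ be a flow commuting with the lattice translations,
for instance the flow of a translation invariant interaction of finite
range. We assume that $\a_t\neq\mathrm{id}$ for all $t\neq0$.

\begin{Thm}\label{spin}
Let $\f$ be a factor state of $\gA$ with $W(\f)<\infty$. Suppose that
$\f$ is not the trace and that $\a$ does not have positive energy in its
representation. Then $\pi_\f(\gA)''$ is of type {\rm III}$_1$, it has a
normal KMS state $\om_0$ at a unique inverse temperature
$\b_0\in(0,\infty)$, and
\[
S(\f\|\om_0)=\b_0W(\f)<\infty .
\]
If $\f$ is passive, then $\f=\om_0$. If $\f$ is $\b$-holomorphic, then
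$\b\leq\b_0$ and $\f=\om_0(d\,\cdot)$, with $d$ conserved and
$\|d\|_{\b_0/(\b_0-\b)}<\infty$.
\end{Thm}
\begin{proof}
By Theorems \ref{res}, \ref{main} and \ref{holo}, it is enough to show
that $\f$ has an aperiodic reservoir. Sending $x\in\gA$ to the sequence
of its translates by $(n,0,\dots,0)$ gives an equivariant embedding of
$\gA$ in $\gC$. Let $(\pi,\xi)$ be the GNS representation of the
restriction of $\chi$ to this copy of $\gA$.

Let $t$ be a common period of the $F_a$. By polarization,
$\pi(\a_t(x))\xi=\pi(x)\xi$ for all $x\in\gA$. Applying this to
$x\a_{-t}(y)$ and to $\a_{-t}(y)$ gives
$\pi(\a_t(x))\pi(y)\xi=\pi(x)\pi(y)\xi$. So $\pi\circ\a_t=\pi$. As $\gA$
is simple, $\a_t=\mathrm{id}$, and thus $t=0$.
\end{proof}

\begin{rem}
Consider the product of factor KMS states of two such systems, at
different positive temperatures. It has a reservoir at each temperature.
By Corollary \ref{zeroth} it is not $\b$-holomorphic for any $\b>0$,
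although its two-point functions are holomorphic on a dense subalgebra.
The same is true of any steady state conjugate to such a product by a
M\o ller isomorphism, as in Ruelle's construction \cite{Ru}.
\end{rem}

\subsection{Spacetimes with a bifurcate Killing horizon}
Consider a globally hyperbolic spacetime with a bifurcate Killing horizon
\cite{KW}. Let $B$ be the bifurcation surface, $\kappa>0$ the surface
gravity, and $\cR$ the exterior region, which is spacelike to $B$. Let
$\cO\mapsto\cA(\cO)$ be a local net on the relatively compact regions of
$\cR$, on which the Killing flow acts covariantly by automorphisms
$\a_t$. Let $\gA$ be the C$^*$-algebra generated by the local observables
with norm continuous orbits. States are assumed to have separable GNS
spaces.

We call a factor state $\f$ of $\gA$ \emph{regular on the horizon} if the
following holds. There are regions $\cO_n\subset\cR$ shrinking to a point
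of $B$, and a bounded sequence $a_n\in\cA(\cO_n)$ with equicontinuous
orbits, such that for all $t$
\begin{equation}\label{scal}
\f(a_n^*\a_t(a_n))\to\om_{\rm vac}(A^*\Lambda_{\kappa t}(A)),\qquad
\f(\a_t(a_n)a_n^*)\to\om_{\rm vac}(\Lambda_{\kappa t}(A)A^*).
\end{equation}
Here $A$ is a non-scalar element of a wedge algebra in some theory on
Minkowski spacetime with a unique vacuum $\om_{\rm vac}$ and the
Bisognano--Wichmann property, and $\Lambda$ is the boost flow of that
wedge.

The Killing flow acts on the tangent space at a point of $B$ as a boost
of rapidity $\kappa t$. So (\ref{scal}) asks that one observable have a
non-trivial short distance limit. It is a form of the scaling hypothesis
of \cite{HNS,Fr}, expressed through sequences of bounded observables as
in \cite{BV}. It involves neither a field equation nor observables
localized on the horizon.

\begin{Thm}\label{hawking}
Let $\f$ be regular on the horizon and $\cM=\pi_\f(\gA)''$. The following
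are equivalent:
\begin{itemize}
\item[$(i)$] some normal state has finite available work;
\item[$(ii)$] some normal state is $\b$-holomorphic for some $\b>0$;
\item[$(iii)$] there is a normal KMS state $\om_0$ at inverse temperature
$2\pi/\kappa$.
\end{itemize}
In this case $\cM$ is of type {\rm III}$_1$, and every normal state
$\psi$ satisfies
\[
W(\psi)=\frac{\kappa}{2\pi}\,S(\psi\|\om_0).
\]
The normal $\b$-holomorphic states are then given by Theorem
\ref{holo}$(a)$ with $\b_0=2\pi/\kappa$. In particular there are none for
$\b>2\pi/\kappa$.
\end{Thm}
\begin{proof}
Clearly $(iii)\Rightarrow(ii)$, and $(ii)\Rightarrow(i)$ by
(\ref{jensen}).

$(i)\Rightarrow(iii)$: The causal relation is closed, so a compact subset
of $\cR$ is spacelike to $\cO_n$ for large $n$. By locality, $a=(a_n)$
belongs to $\gC$, and the limits in (\ref{scal}) are $F_a$ and $G_a$. The
boosts are mixing in the vacuum, and the vacuum is separating for the
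wedge algebra. Hence
\[
\lim_{t\to\infty}F_a(t)=|\om_{\rm vac}(A)|^2<F_a(0),
\]
and $F_a$ has no non-zero period. By the Bisognano--Wichmann property,
$F_a$ and $G_a$ satisfy the KMS relation at $2\pi/\kappa$. So every
normal state has an aperiodic reservoir at inverse temperature
$2\pi/\kappa$, and Corollary \ref{zeroth} gives $(iii)$.

The remaining assertions follow from Theorems \ref{res} and \ref{holo}.
\end{proof}

\begin{Cor}
Suppose that $\cR$ is bounded by two bifurcate horizons of the same
Killing flow with different surface gravities, as in the
Schwarzschild--de Sitter spacetime. A factor state that is regular on
both horizons has infinite available work.
\end{Cor}
\begin{proof}
By the previous proof, it has reservoirs at two different temperatures.
Apply Corollary \ref{zeroth}.
\end{proof}

\section{Conclusion}
For a pure phase of type III$_1$, or one with a reservoir, a finite bound
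on the work extractable from one copy implies the existence of a
temperature, possibly zero or infinite. In type III$_1$ and at positive
temperature, the best bound is the temperature times the relative entropy
to equilibrium. The energy bounds of Guido and Longo are refinements of
this bound, in which the relative entropy is replaced by an $L^p$ norm.
They select normal perturbations of equilibrium, and they exclude steady
states with reservoirs at two temperatures.

Three limitations should be kept in mind. Except in Theorem
\ref{passive}, our results concern factor states. Outside type III$_1$ we
have not computed the available work in the positive energy case. For
black holes, regularity on the horizon is a hypothesis, and Theorem
\ref{hawking} gives a criterion for the existence of an equilibrium state
whose verification in a given interacting model is a separate problem.

\end{document}
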